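\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
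\newcommand{\wA}{\widetilde A}
\newcommand{\er}{\mathfrak e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Exponentially long life of solitary water waves\\ with weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two dimensional water waves of finite depth with Bond number
$0<b<1/3$. In this regime the KdV solitary wave resonates with capillary
ripples and is expected to radiate. We construct a localized profile of
amplitude $O(\e^2)$, close to the KdV soliton, and prove that the solutions of
the full Euler equations which start exponentially close to it exist, and stay
exponentially close to its uniform translation, for times exponentially long
in $1/\e$. Larger perturbations, of size $\delta$, remain small for a time
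which is a negative power of $\delta$. No a priori bound on the solution and
no spectral hypothesis is assumed.
\end{abstract}

\section{Introduction and statement of the main result}

\subsection{Introduction}

The irrotational motion of a two dimensional layer of perfect fluid, with unit
depth and unit gravity, is governed by the system
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi ,\qquad
\psi_t=-\eta-\frac{\psi_x^2}{2}
+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}
+b\,\p_x\frac{\eta_x}{\sqrt{1+\eta_x^2}} ,\qquad x\in\R .
\end{equation}
Here $\eta$ is the elevation of the surface, $\psi$ is the trace on it of the
velocity potential, and the Bond number $b$ measures the surface tension. The
Dirichlet--Neumann operator is $G(\eta)\psi=\sqrt{1+\eta_x^2}\,\p_{\bf n}\Phi$,
where $\Phi$ is harmonic in the fluid, equals $\psi$ on the surface and has
zero normal derivative on the flat bottom. We assume
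\begin{equation}\label{bond}
0<b<\tfrac13 ,\qquad\text{and we put}\quad \beta:=\tfrac13-b .
\end{equation}
For water, \eqref{bond} holds as soon as the depth exceeds about half a
centimetre.

The KdV approximation predicts a solitary wave of elevation
\begin{equation}\label{kdvwave}
\eta\approx\psi_x\approx\beta\e^2Q(\e(x-ct)) ,\qquad
Q(X):=\sech^2(X/2) ,\qquad c^2=1+\beta\e^2 ,
\end{equation}
with $\e$ small. However, the phase velocity of the linear waves,
\begin{equation}\label{nu}
\nu(k):=\Big((1+bk^2)\frac{\tanh k}{k}\Big)^{1/2}=1-\frac\beta2k^2+O(k^4) ,
\end{equation}
tends to infinity with $|k|$, so it equals $c$ at a wave number of order one.
The wave \eqref{kdvwave} therefore resonates with a capillary ripple. It is
expected to emit such ripples and to be only metastable. The problem is to
prove that it nevertheless has a very long life.

We prove here that its life is at least exponentially long. Precisely, there
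are $\kappa_1>0$, a localized profile $\eta_\e$ close to \eqref{kdvwave} and an
open set of initial data of finite energy, whose solutions exist and satisfy
\begin{equation}\label{informal}
\sup_x|\eta(t,x)-\eta_\e(x-ct)|\le e^{-\kappa_1/\e}\qquad\text{for}\quad
|t|\le e^{\kappa_1/\e} .
\end{equation}

\medskip

The earlier work falls into three groups. The first deals with steady
solutions. Under \eqref{bond}, Beale \cite{Be} and Sun \cite{Su91} constructed
generalized solitary waves, in which the core \eqref{kdvwave} comes with
periodic ripples extending to infinity. The ripples can be taken exponentially
small \cite{SS,Lo}, and for $b$ close to $1/3$ they cannot vanish \cite{Su99}.
A wave with ripples has infinite energy, and these results do not describe the
evolution of localized data.

The second group deals with the Cauchy problem. The KdV approximation of
\eqref{WW} was justified by Schneider and Wayne \cite{SW}, Iguchi \cite{Ig} and
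D\"ull \cite{Du} for times of order $\e^{-3}$. As far as we know, this is the
time scale over which the wave \eqref{kdvwave} was known to survive. For longer
times there are formal and numerical studies of model equations, notably
\cite{BGK} on the fifth order KdV equation. Wright \cite{Wr} gives a complete
analysis of a linear toy model, and points out the lack of a rigorous
description of radiating solitary waves in the systems where they actually
occur.

The third group deals with the stability of exact solitary waves, in regimes
where there is no resonance. For $b>1/3$ there are waves of depression
\cite{AK}. They are constrained minimizers of the energy, and are orbitally
stable as long as the solution exists and stays bounded in a stronger norm
\cite{Mie,Bu}. Similar results hold, under \eqref{bond}, for the oscillating
wave packets which are slower than all linear waves \cite{GW}. The variational
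method does not apply to \eqref{kdvwave}, since the Hessian of the
energy--momentum functional has infinitely many directions of each sign. The
same happens for $b=0$, where Pego and Sun \cite{PS} proved linear asymptotic
stability in a norm with an exponential weight. Theirs is the work closest to
ours. It relies on the fact that all linear waves are slower than the solitary
wave, and this fails for every $b>0$.

\subsection{Main result}

The potential of a solitary wave has different limits at $\pm\infty$, so we use
the unknown $U=(\eta,\xi)$, $\xi:=\psi_x$, and we differentiate the second
equation of \eqref{WW} with respect to $x$. We work in the spaces
\[
\cE^r:=H^{r+1}(\R)\times H^{r-1/2}(\R) ,
\]
whose norms are denoted by $\|\cdot\|_r$. The energy space is $\cE^0$. By a
solution on an interval $I$ we mean one of class
$C(I;\cE^{3/2})\cap C^1(I;\cE^0)$.

\begin{theorem}\label{main}
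Fix $b\in(0,1/3)$ and $s=3n/2$, with $n\ge2$ an integer. There exist positive
constants $\e_0,\delta_0,\kappa$ and a family $U_\e=(\eta_\e,\xi_\e)$,
$0<\e<\e_0$, of smooth, even, exponentially decaying functions with the
following properties.
\begin{itemize}
\item[(i)] As $\e\to0$, $\e^{-2}U_\e(\cdot/\e)\to\beta(Q,Q)$ in every Sobolev
space $H^r$.
\item[(ii)] Let $c=\sqrt{1+\beta\e^2}$, and let $U_0\in\cE^s$ satisfy
\begin{equation}\label{data}
\|U_0-U_\e\|_s\le\delta ,\qquad\text{where}\quad e^{-\kappa/\e}\le\delta\le\delta_0 .
\end{equation}
Then \eqref{WW} has a solution $U$ with datum $U_0$, defined for
$|t|\le\delta^{-1/11}$, such that
\begin{equation}\label{mainest}
\|U(t,\cdot+ct)-U_\e\|_s\le\delta^{1/2} ,\qquad |t|\le\delta^{-1/11} .
\end{equation}
There is only one solution with these properties.
\end{itemize}
\end{theorem}

The choice $\delta=e^{-\kappa/\e}$ gives \eqref{informal}, and also the
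following statement.

\begin{corollary}\label{cor}
If $\|U_0-U_\e\|_s\le e^{-\kappa/\e}$, then the solution exists for
$|t|\le e^{\kappa/(11\e)}$. Uniformly for such data and times,
\[
\sup_x\Big|\eta(t,x)-\beta\e^2\sech^2\frac{\e(x-ct)}2\Big|=o(\e^2)
\qquad\text{as }\e\to0 .
\]
\end{corollary}

\begin{remark}
The existence of the solution over these times is part of the conclusion. The
exponentially long time is obtained only for exponentially small
perturbations. Some link between $\delta$ and the time is to be expected in a
result of this kind: as far as we know, even near the state of rest only
lifespans polynomial in $1/\delta$ are available for general data of size
$\delta$ in $\cE^s$.
\end{remark}

\begin{remark}
The theorem is a lower bound on the lifetime. We do not prove that the wave
eventually decays, and we make no claim of optimality for $\kappa$ or for the
exponents $1/2$ and $1/11$.
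\end{remark}

\subsection{Scheme of the proof}

There are three steps. In the first we construct $U_\e$ so that, in the moving
frame, the part of the Hamiltonian which is linear in $U-U_\e$ is exponentially
small. To do so we add to the steady equation a Fourier multiplier $\rho$ which
is huge at the resonant wave number and exponentially small on long analytic
waves. Removing the linear terms up to a tiny remainder, and then using bounds
on the linearized flow, is a known way of reaching long times; for NLS solitons
in a potential see \cite{BM}.

The second step is the main one. We prove that the flow linearized at $U_\e$
grows at most like $t^4$ for exponentially long times. This follows from a
resolvent estimate. For a given value of the spectral parameter only finitely
many wave numbers are resonant. Since $U_\e$ is analytic and varies slowly, an
Agmon type estimate in Fourier space decouples them up to exponentially small
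errors. Near a nonzero resonant wave number the symplectic form has a definite
Krein signature, which prevents growth. Near zero the multiplier $\rho$ is
negligible, so we may insert it as an artificial damping. It suppresses the
fast capillary waves and makes the exponential weights of Pego and Weinstein
\cite{PW} usable again. The conformal form of the linearized equation and the
spectral comparison with KdV follow \cite{PS}. The weight is removed by a
splitting of the kind introduced by Mizumachi \cite{Miz}.

In the third step we recover the derivatives lost in the Duhamel formula. We
use an energy built from time derivatives of the solution, a device employed
for \eqref{WW} by Rousset and Tzvetkov \cite{RT}. Its rate of change is cubic
in the distance from $U_\e$, up to exponentially small terms.

Section \ref{s.ham} collects the properties of the Hamiltonian. In Section
\ref{s.wave} we construct $U_\e$, and in Section \ref{s.conf} we compute the
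linearized operator. Section \ref{s.lin} contains the linear estimate, and
Section \ref{s.nl} the nonlinear estimates and the proof of Theorem \ref{main}.
Two computations are postponed to the appendices.

\section{The Hamiltonian and its Hessian}\label{s.ham}

We write $D=-i\p$ and $\la k\ra=(1+|k|^2)^{1/2}$. The $L^2$ norm is $\|\cdot\|$,
and $\la\cdot,\cdot\ra$ is the $L^2$ pairing. The parameter $\e$ is always
taken small enough. The constants implicit in $\lesssim$ and $O(\cdot)$ may
depend on $b$ and on the regularity indices, but not on $\e$, $\delta$ or the
time.

We use the following standard facts, valid when $\inf\eta>-1$; see
\cite[Chapter 3 and Appendix A]{La13} and \cite{La05}.
\begin{itemize}
\item[(G1)] For $\sigma\ge1$ the map $(\eta,\psi_x)\mapsto G(\eta)\psi$ is
smooth from $H^{\sigma+1}\times H^\sigma$ to $H^\sigma$.
\item[(G2)] The quantity $\la\phi,G(\eta)\phi\ra$ is the Dirichlet integral of
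the harmonic extension of $\phi$. It is a bounded quadratic form in
$\phi_x\in H^{-1/2}$, which depends smoothly on $\eta\in H^2$.
\item[(G3)] One has $d_\eta G(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\p_x(v\zeta)$,
where
\[
B:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2} ,\qquad v:=\psi_x-B\eta_x
\]
are the vertical and the horizontal velocity at the surface.
\end{itemize}
We also use the local theory of \cite{ABZ}, with the continuation criterion of
\cite{dPN}.
\begin{itemize}
\item[(LE)] If $\eta_0,\psi_0\in H^\infty$ and $\inf\eta_0>-1$, then
\eqref{WW} has a local solution with values in $H^\infty\times H^\infty$. It
can be continued in this class as long as $\|(\eta,\psi_x)\|_3$ stays bounded
and $1+\eta$ stays bounded away from zero.
\end{itemize}

From now on we work in a frame moving with speed $c\in[1,2]$. There the
equations take Zakharov's Hamiltonian form
\begin{gather}\label{ham}
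U_t=\cF(U):=\cJ\nabla H(U) ,\qquad
\cJ:=-\begin{pmatrix}0&\p_x\\ \p_x&0\end{pmatrix} ,\\
H(U):=\frac12\la\psi,G(\eta)\psi\ra
+\int\Big(\frac{\eta^2}2+b\big(\sqrt{1+\eta_x^2}-1\big)-c\,\eta\xi\Big)dx .\nonumber
\end{gather}
By (G1), $\cF$ is smooth from $\cE^{r+3/2}$ to $\cE^r$ for every $r\ge0$, on the
set $\inf\eta>-1$. Its differential is $\cF'(U)=\cJ L(U)$, where $L(U)$ is the
Hessian of $H$.

\begin{lemma}\label{l.hess}
Let $V=(\zeta,\dot\xi)$ and $\phi_x:=\dot\xi-(B\zeta)_x$. Then
\begin{equation}\label{hess}
\la L(U)V,V\ra=\la\phi,G(\eta)\phi\ra+\int\Big(2(v-c)\zeta\phi_x
+\big(1+(v-c)B_x\big)\zeta^2+\frac{b\,\zeta_x^2}{(1+\eta_x^2)^{3/2}}\Big)dx .
\end{equation}
The map $U\mapsto L(U)$ is smooth from a neighbourhood of $0$ in $\cE^{3/2}$ to
the bounded symmetric operators from $\cE^0$ to
$(\cE^0)^*=H^{-1}\times H^{1/2}$.
\end{lemma}

Formula \eqref{hess} is known (cf.\ \cite{La05,RT}). The proof of the lemma is
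in Appendix \ref{a.hess}.

\begin{remark}\label{r.skew}
If $\Theta\in(\cE^0)^*$ and $\cJ\Theta\in\cE^0$, then
$\Theta\in H^{1/2}\times H^2$, and an integration by parts gives
$\la\Theta,\cJ\Theta\ra=0$.
\end{remark}

We now diagonalize the problem at $U=0$. Put $\cC:=D\coth D$ and
\[
\Sigma(u,w)=(z_+,z_-) ,\qquad
z_\pm:=\frac1{\sqrt2}\Big((1+bD^2)^{1/2}u\pm\cC^{-1/2}w\Big) .
\]
The map $\Sigma$ is an isomorphism from $\cE^r$ to $H^r\times H^r$. Define
\[
\Omega(k):=k\nu(k) ,\qquad \Omega_\pm(k):=ck\mp\Omega(k) .
\]
Then $\Sigma\cJ\Sigma^*=J$ and $L(0)=\Sigma^*\cL_0\Sigma$, where $J$ and $\cL_0$
are the Fourier multipliers
\begin{equation}\label{flat}
J=\diag(-i\Omega,i\Omega) ,\qquad
\cL_0=\diag\Big(1-\frac c\nu,1+\frac c\nu\Big) ,\qquad
J\cL_0=\diag(i\Omega_+,i\Omega_-) .
\end{equation}
Both $|\Omega|$ and $|\Omega_\pm|$ grow like $|k|^{3/2}$. Fix a bounded symmetric
interval outside which $\nu\ge4$, and let $P$ be the Fourier projector on it.
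By \eqref{flat} and Lemma \ref{l.hess} there is $C_0$ such that, for
$\|U\|_{3/2}$ small,
\begin{equation}\label{coer}
\|V\|_0^2\lesssim\la L(U)V,V\ra+C_0\|PV\|_0^2 .
\end{equation}

\section{The approximate solitary wave}\label{s.wave}

Until the end of Section \ref{s.conf} we let the speed vary at fixed $\e$:
\[
c^2=1+\beta\e^2\mu ,\qquad |\mu-1|\le1/20 .
\]
The wave of Theorem \ref{main} corresponds to $\mu=1$. The function
$Q_\mu(X):=\mu Q(\sqrt\mu X)$ solves $(\mu-\p_X^2)Q_\mu=\frac32Q_\mu^2$, and we
put $\dot Q:=\p_\mu Q_\mu|_{\mu=1}$.

We parametrize the surface conformally as $\alpha\mapsto(h(\alpha),y(\alpha))$,
where
\[
h'=1+\cC y ,\qquad h(0)=0 ,\qquad \Delta:=h'^2+y'^2 .
\]
Bernoulli's law for a steady wave reads $F(y,c)=0$, with
\begin{equation}\label{bern}
F(y,c):=\frac{c^2}2\Big(\frac1\Delta-1\Big)+y-b\,\frac{h'y''-y'h''}{\Delta^{3/2}}
=-m(D)y+N(\cC y,y',y'',\cC y') .
\end{equation}
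Here $m(k):=c^2k\coth k-1-bk^2$. The function $N$ is analytic near $0$,
vanishes there to second order, and satisfies
$N(q,0,0,0)=\frac32c^2q^2+O(q^3)$. The resonance shows up as a real zero of
$m$.

We use the slow variable $X=\e\alpha$. The wave numbers dual to $\alpha$ and
$X$ are $k$ and $K=k/\e$. We fix $a:=1/4$.

\begin{lemma}\label{l.symb}
There exists $k_*>0$ such that the symbols
\[
\rho(k):=e^{-k_*/\e}\cosh(k/\e) ,\qquad \ell_\pm(k):=\rho(k)-i\Omega_\pm(k)
\]
satisfy, for $k=\e K$,
\begin{align}
&|m(k)+\rho(k)|\gtrsim\e^2\la K\ra^2 &&\text{if }|\im K|\le a ,\label{sy1}\\
&\re\ell_\pm\ge0 ,\qquad 1+\re\ell_\pm\gtrsim\la k\ra^2 &&\text{if }0\le\im K\le a ,\label{sy2}\\
&\re\ell_+\gtrsim\e^3\la K\ra^2\la k\ra ,\qquad \re\ell_-\gtrsim\e\la k\ra^2
&&\text{if }\im K=a .\label{sy3}
\end{align}
\end{lemma}

The proof is in Appendix \ref{a.symb}.

\begin{definition}
For $\sigma>0$, $\cY_\sigma$ is the space of the functions $f(X)$ which are
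holomorphic for $|\im X|<\sigma$ and have finite norm
$\sup_{|\tau|<\sigma}\|\cosh(aX)f(X+i\tau)\|_{H^1(\R)}$.
\end{definition}

The space $\cY_\sigma$ is a Banach algebra, and $Q_\mu\in\cY_3$. An equivalent
norm is
\[
\sum_\pm\big\|\la K\ra e^{\sigma|K|}\hat f(K\pm ia)\big\|_{L^2(\R)} ,
\]
and it dominates $\int e^{\sigma|K|}|\hat f(K)|\,dK$. So a multiplier which is
holomorphic and bounded for $|\im K|\le a$ acts on $\cY_\sigma$, with norm
controlled by its supremum. Moreover $\cosh D_X$ maps $\cY_{\sigma+1}$ to
$\cY_\sigma$.

\begin{proposition}\label{p.wave}
For $\e$ small and $\mu$ near $1$ there is a real even function
$y(\alpha)=\beta\e^2Y(\e\alpha)$, with $Y\in\cY_3$ of class $C^1$ in $\mu$, such
that
\begin{equation}\label{modif}
F(y,c)=\rho(D)y .
\end{equation}
At $\mu=1$ one has $Y\to Q$ and $\p_\mu Y\to\dot Q$ in $\cY_3$ as $\e\to0$.
\end{proposition}

\begin{proof}
Put $M_\e(K):=(m+\rho)(\e K)/(\beta\e^2)$ and $Y=M_\e^{-1}f$. Equation
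\eqref{modif} becomes
\[
\Psi_\e(f,\mu):=f-(\beta\e^2)^{-2}N\big(\beta\e^2\,\Xi_\e(D_X)f\big)=0 ,\qquad
\Xi_\e(K):=\frac{\big(\cC(k),\,ik,\,-k^2,\,ik\,\cC(k)\big)}{M_\e(K)} .
\]
In the strip $|\im K|\le a$ we have $M_\e\to\mu+K^2$ locally uniformly,
$|M_\e|\gtrsim\la K\ra^2$ by \eqref{sy1}, and $|\cC(k)|\lesssim\la k\ra$. Hence
\[
M_\e^{-1}\to(\mu+K^2)^{-1} ,\qquad \Xi_\e\to\big((\mu+K^2)^{-1},0,0,0\big)
\]
uniformly in the strip. The $\mu$-derivatives converge too, because
$\p_\mu M_\e=\cC(k)$. It follows that $\Psi_\e$ converges in the $C^1$ norm, for
$f$ in bounded subsets of $\cY_3$, to
\[
\Psi_0(f,\mu)=f-\tfrac32\big((\mu-\p_X^2)^{-1}f\big)^2 .
\]
All these maps preserve real even functions, and $\Psi_0$ vanishes at
$f=(\mu-\p_X^2)Q_\mu$. For $\mu=1$ its differential there is
$1-3Q(1-\p_X^2)^{-1}$. The second term is compact on $\cY_3$: on the lines
$\im X=\pm3$ it acts as $3Q(X\pm3i)(1-\p_X^2)^{-1}$, which gains both
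regularity and decay. The differential is injective on even functions, since
the kernel of $1-\p_X^2-3Q$ in $H^2$ is spanned by the odd function $Q'$. So it
is invertible on them, and the implicit function theorem gives the result.
\end{proof}

\begin{remark}\label{r.calc}
A multiplier of polynomial growth, holomorphic for $|\im K|\le a$, maps
$\cY_\sigma$ to $\cY_{\sigma'}$ for every $\sigma'<\sigma$. Thus the functions
built from $Y$ and $\p_\mu Y$ by means of $\p$, $\cC$, $\Sigma$, products and
power series converge to their formal limits in $\cY_\sigma$ for every
$\sigma<3$. In the same way $\rho(D)Y$ and $\rho(D)\p_\mu Y$ are
$O(e^{-k_*/\e})$ in $\cY_2$.
\end{remark}

Since $h'=1+O(\e^2)$, the map $h$ is an odd diffeomorphism of $\R$. We define
$U_\e=(\eta_\e,\p_x\psi_\e)$ by
\begin{equation}\label{defU}
\eta_\e\circ h=y ,\qquad \psi_\e\circ h=c\,(h-\alpha) ,\qquad\text{so that}\quad
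U_\e\circ h=\Big(y,\frac{c\,\cC y}{h'}\Big) .
\end{equation}

\begin{corollary}\label{c.res}
For $\mu=1$ the function $U_\e$ is smooth, even and exponentially decaying, and
it satisfies item (i) of Theorem \ref{main}. For every $r\ge0$,
\begin{equation}\label{res}
\|U_\e\|_r\lesssim\e^{3/2} ,\qquad \|\cF(U_\e)\|_r\lesssim e^{-k_*/\e} .
\end{equation}
\end{corollary}

\begin{proof}
The function $\e h(X/\e)-X$ is $O(\e^2)$ together with all its derivatives. So
everything but the last bound follows from \eqref{defU} and Remark
\ref{r.calc}.

Let $Z(\omega)$, $\omega=\alpha+i\tau$, be the holomorphic function on the strip
$-1<\tau<0$ with
\[
\im Z=\tau+\frac{\sinh((1+\tau)D)}{\sinh D}\,y ,\qquad Z|_{\tau=0}=h+iy .
\]
Since $Z'=1+O(\e^2)$, it maps the strip conformally onto the fluid domain. The
function $c(Z-\omega)$ is real on the bottom and equals
$(\psi_\e+ic\eta_\e)\circ h$ on the top. Hence it is the complex potential of
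the flow. This gives $G(\eta_\e)\psi_\e=-c\,\p_x\eta_\e$ and
$(v-iB)\circ h=c-c/Z'$, that is
\begin{equation}\label{vel}
(v-c)\circ h=-\frac{c\,h'}{\Delta} ,\qquad B\circ h=-\frac{c\,y'}{\Delta} .
\end{equation}
In particular $B=(v-c)\eta_x$, and therefore
\[
-c\psi_x+\tfrac12\psi_x^2-\tfrac12(1+\eta_x^2)B^2=\tfrac12\big((v-c)^2+B^2-c^2\big) .
\]
So $\nabla_\eta H(U_\e)\circ h=F(y,c)$, and \eqref{modif} yields, for every $\mu$
near $1$,
\begin{equation}\label{res2}
\cF(U_\e)=\Big(0,\,-\p_x\big[(\rho(D)y)\circ h^{-1}\big]\Big) .
\end{equation}
Remark \ref{r.calc} now gives the last bound.
\end{proof}

\section{The linearized equation in conformal coordinates}\label{s.conf}

Take $\mu=1$. For $V=(\zeta,\dot\xi)$, with $\phi$ as in Lemma \ref{l.hess} at
$U=U_\e$, define
\[
u:=h'\,\zeta\circ h ,\qquad w:=h'\,\phi_x\circ h ,\qquad \cT V:=\Sigma(u,w) .
\]
The map $f\mapsto h'f\circ h$ and its inverse are uniformly bounded on $H^1$,
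and by duality on $H^{-1/2}$. So $\cT:\cE^0\to L^2$ is an isomorphism, with
bounds uniform in $\e$.

\begin{lemma}\label{l.A}
For $V\in\cE^{3/2}$ one has $\cT\cF'(U_\e)V=A\cT V$, where
\[
A:=J\cL ,\qquad \cL:=\cL_0+\cK ,\qquad D(A):=\{z\in L^2:\ \cL z\in H^{3/2}\} .
\]
The operator $\cK$ is self-adjoint on $L^2$, and is a finite sum
\begin{equation}\label{K}
\cK=\e^2\sum_i\mathsf m_i(D)\,q_{i,\e}(\e\alpha)\,\mathsf n_i(D) .
\end{equation}
The matrix symbols $\mathsf m_i(k),\mathsf n_i(k)$ do not depend on $\e$, and are
bounded and holomorphic in a strip around the real axis. As $\e\to0$, the
functions $q_{i,\e}$ converge in $\cY_2$ to limits $q_i$. The $(+,+)$ entry of
$\cK_0:=\sum_i\mathsf m_i(0)q_i\mathsf n_i(0)$ is $\frac32\beta Q$.
\end{lemma}

\begin{proof}
A direct computation shows that each of the two maps
$V\mapsto(\zeta,\phi_x)\mapsto(u,w)$ preserves $\cJ$. Hence $\cT\cJ\cT^*=J$. We
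change variable in \eqref{hess}, using \eqref{vel} and the conformal invariance
of the Dirichlet integral, and we find
\[
\la L(U_\e)V,V\ra=\la w,\cC^{-1}w\ra+\int\Big(2p\,uw+g\,u^2
+\frac{b\,h'^2}{\Delta^{3/2}}\big((u/h')'\big)^2\Big)d\alpha ,
\]
where $p:=-c/\Delta$ and $g:=(1+p\,(B\circ h)')/h'$. For $y=0$ this is
$\la\cL_0z,z\ra$, with $z=\cT V$. Thus $L(U_\e)=\cT^*\cL\cT$, with
\[
\la\cK z,z\ra=\int\Big(2(p+c)uw+(g-1)u^2
+\frac{b}{\Delta^{3/2}}\Big(u'-\frac{h''}{h'}u\Big)^2-b\,u'^2\Big)d\alpha .
\]
Write $w=w_0+w_1'$, with $w_0=(1+D^2)^{-1}w$ and $w_1=-w_0'$, and integrate by
parts the term containing $w_1'$. The integrand becomes a quadratic form in
$u,u',w_0,w_1$. Each of these is obtained from $z$ through a bounded
holomorphic multiplier, so Remark \ref{r.calc} gives \eqref{K}.

At $k=0$ the symbols of $u'$ and $w_1$ vanish, while $u$ and $w_0$ reduce to
$(z_+\pm z_-)/\sqrt2$. Moreover
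\[
\e^{-2}(p+c)\to2\beta Q ,\qquad \e^{-2}(g-1)\to-\beta Q ,\qquad \e^{-2}h''\to0 .
\]
So the $(+,+)$ entry of $\cK_0$ is $\frac12(4-1)\beta Q$.
\end{proof}

Translations and changes of speed give an approximate Jordan chain.

\begin{lemma}\label{l.jordan}
There are functions $e_1,e_2$ of the variable $X$ which converge in $\cY_2$ to
$(Q',0)$ and $(\dot Q,0)$ respectively, and satisfy
\[
\|Ae_1\|_{\cY_1}+\Big\|Ae_2+\frac{\beta\e^3}{2c}e_1\Big\|_{\cY_1}\lesssim e^{-k_*/\e} .
\]
\end{lemma}

\begin{proof}
Put $e_1:=(\sqrt2\beta\e^3)^{-1}\cT\p_xU_\e$ and
$e_2:=(\sqrt2\beta\e^2)^{-1}\cT\p_\mu U_\e$. For any function $f(\alpha,\mu)$,
\[
\big[\p_x(f\circ h^{-1})\big]\circ h=\frac{f'}{h'} ,\qquad
\big[\p_\mu(f\circ h^{-1})\big]\circ h=\p_\mu f-\frac{f'}{h'}\,\p_\mu h .
\]
The function $\p_\mu h=\beta\e\int_0^X\cC\p_\mu Y$ is holomorphic, and is $O(\e)$
together with its derivative, for $|\im X|\le\sigma<3$. So multiplication by it
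has norm $O(\e)$ on $\cY_\sigma$. The convergence of $e_1,e_2$ now follows from
\eqref{defU} and Remark \ref{r.calc}.

Next, $\cF$ commutes with translations, $(\p_c\cF)(U)=\p_xU$ and
$\p_\mu c=\beta\e^2/(2c)$. Therefore
\[
\cF'(U_\e)\p_xU_\e=\p_x[\cF(U_\e)] ,\qquad
\cF'(U_\e)\p_\mu U_\e+\frac{\beta\e^2}{2c}\p_xU_\e=\p_\mu[\cF(U_\e)] .
\]
We apply $\cT$, and we estimate the right hand sides by \eqref{res2}, the two
formulas above and Remark \ref{r.calc}.
\end{proof}

\section{Growth of the linearized flow}\label{s.lin}

\begin{theorem}\label{t.lin}
The operator $A$ generates a strongly continuous group on $L^2$. There exists
$\kappa_0>0$ such that
\[
\|e^{tA}\|\lesssim(1+t)^4 ,\qquad 0\le t\le e^{\kappa_0/\e} .
\]
\end{theorem}

The proof takes the whole section, in which functions are complex valued. We
denote by $L^2_a$ and $H^2_a$ the spaces of the functions $z$ such that
$e^{a\e\alpha}z$ belongs to $L^2$ and $H^2$ respectively. On $L^2_a$ a
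multiplier acts through its values on the line $\im K=a$. If it is bounded and
holomorphic for $0\le\im K\le a$, its actions on $L^2$ and on $L^2_a$ agree on
the intersection. By \eqref{K} and the decay of the $q_{i,\e}$,
\begin{equation}\label{Kmap}
\cK=O(\e^2)\quad\text{on }L^2,\ H^2,\ L^2_a,\ H^2_a ,\quad
\text{from }L^2_a\text{ to }L^2 ,\quad\text{and from }H^2\text{ to }H^2_a .
\end{equation}
For $S\subset\R$ we write $\one_S$ for the Fourier projector on $\{k\in S\}$.
The first lemma says that $\cK$ is almost local in Fourier space.

\begin{lemma}\label{l.loc}
If $\varphi(k)$ is real and $2$-Lipschitz, then
$\|e^{\varphi(D)/\e}\cK e^{-\varphi(D)/\e}\|\lesssim\e^2$. If
$\dist(S_1,S_2)\ge d$, then $\one_{S_1}\cK\one_{S_2}=O(e^{-d/\e})$ on $L^2$ and on
$H^2$.
\end{lemma}

\begin{proof}
In the variable $K$, multiplication by $q_{i,\e}$ is a convolution with
$\hat q_{i,\e}$. The conjugation multiplies its kernel by at most
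$e^{2|K-K'|}$, and $\int e^{2|K|}|\hat q_{i,\e}|\,dK\lesssim1$. This proves the
first claim. For the second take $\varphi=\min(\dist(k,S_2),d)$, and in the
case of $H^2$ add $\e\log(1+k^2)$ to it.
\end{proof}

We now study the damped operator
\[
\wA:=A-\rho(D)=-\diag(\ell_+,\ell_-)+J\cK ,
\]
first on $L^2_a$, with domain $\{z\in L^2_a:\rho(D)z\in L^2_a\}$. We put
$R(\lambda):=(\lambda+\diag(\ell_+,\ell_-))^{-1}$. We need the following result
of Pego and Weinstein \cite{PW}, which holds for $0<a<1/\sqrt3$.

\begin{itemize}
\item[(PW)] Consider $A_{\rm KdV}:=\frac\beta2\p_X(1-\p_X^2-3Q)$ on
$L^2(e^{2aX}dX)$. For $\theta>0$ small, the only point of its spectrum in
$\{\re\Lambda\ge-\theta\}$ is $0$. This is an eigenvalue of algebraic
multiplicity two, with generalized eigenspace spanned by $Q'$ and $\dot Q$.
\end{itemize}

\begin{lemma}\label{l.weight}
If $\re\lambda\ge0$ and $|\lambda|\ge e^{-k_*/(4\e)}$, then $\lambda-\wA$ is
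invertible on $L^2_a$, and
\[
\|(\lambda-\wA)^{-1}\|_{L^2_a\to L^2_a}\lesssim\e^{-3}+|\lambda|^{-2} .
\]
\end{lemma}

\begin{proof}
We pass to the variable $X$, which does not change operator norms, and we put
$\lambda=\e^3\Lambda$. Let $d_\pm:=\Lambda+\e^{-3}\ell_\pm(\e K)$. By \eqref{sy3}
we can fix $\theta$ in (PW) so small that
\[
\re d_+\gtrsim\la K\ra^2\la k\ra ,\qquad \re d_-\gtrsim\e^{-2}\la k\ra^2
\qquad\text{for }\re\Lambda\ge-\theta ,\ \im K=a .
\]

\emph{Step 1: the limit $\e\to0$.} The symbols of $\e^3R$ and of $\e^2RJ$ are
\[
\diag\Big(\frac1{d_+},\frac1{d_-}\Big)\qquad\text{and}\qquad
\diag\Big(\frac{-iK\nu(k)}{d_+},\frac{iK\nu(k)}{d_-}\Big) .
\]
Since $|\nu(k)|\lesssim\la k\ra$, the second entries are $O(\e)$ and the first
ones are $O(\la K\ra^{-1})$. Moreover $d_+-\Lambda\to-\frac{i\beta}2K(1+K^2)$
locally uniformly in $K$. Put
$R_0:=(\Lambda-\frac\beta2\p_X(1-\p_X^2))^{-1}$. We obtain
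\[
\e^3R\to\diag(R_0,0) ,\qquad \e^2RJ\to\diag(-R_0\p_X,0)
\]
in operator norm, uniformly for $\re\Lambda\ge-\theta$.

Next, $(1-\p_X)^{-1}\e^{-2}\cK\to(1-\p_X)^{-1}\cK_0$ in norm. Indeed, in each term
of \eqref{K}, the operator
$(1-\p_X)^{-1}(\mathsf m_i(\e D_X)-\mathsf m_i(0))$ tends to zero in norm, and
$q_{i,\e}\to q_i$ uniformly. Furthermore $(1-\p_X)^{-1}q_i$ is compact, and
$\mathsf n_i(\e D_X)^*\to\mathsf n_i(0)^*$ strongly. Since $R_0\p_X(1-\p_X)$ is
bounded uniformly in $\Lambda$, we conclude that
\[
\Gamma_\e:=RJ\cK\ \longrightarrow\ \Gamma_0:=\diag(-R_0\p_X,0)\,\cK_0
\]
in norm, uniformly for $\re\Lambda\ge-\theta$.

\emph{Step 2: the region $|\Lambda|\ge\theta$.} The operator $\Gamma_0$ is
compact, and $1-\Gamma_0$ is upper triangular, with diagonal entries
$R_0(\Lambda-A_{\rm KdV})$ and $1$. By (PW), $1-\Gamma_0$ is invertible for
$\Lambda\ne0$. Also, $\Gamma_0$ is continuous in $\Lambda$ and tends to zero as
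$|\Lambda|\to\infty$. So $(1-\Gamma_0)^{-1}$ is uniformly bounded on
$\{\re\Lambda\ge-\theta,\ |\Lambda|\ge\theta\}$, and by Step 1 the same holds
for $(1-\Gamma_\e)^{-1}$.

A solution $z\in L^2_a$ of $z=Rf+\Gamma_\e z$ belongs to $H^2_a$, and then, by
\eqref{Kmap}, to the domain of $\wA$. Hence on this region
\begin{equation}\label{conv}
(\Lambda-\e^{-3}\wA)^{-1}=(1-\Gamma_\e)^{-1}\e^3R\ \longrightarrow\
\diag\big((\Lambda-A_{\rm KdV})^{-1},0\big)
\end{equation}
uniformly, and the left hand side is $O(1)$.

\emph{Step 3: the disc $|\Lambda|\le\theta$.} Let $\Pi$ be the Riesz projector
of $\e^{-3}\wA$ for the circle $|\Lambda|=\theta$. By \eqref{conv} it converges in
norm to a projector onto the span of $(Q',0)$ and $(\dot Q,0)$. So it has rank
two, and by Lemma \ref{l.jordan} the vectors $\Pi e_1,\Pi e_2$ form a uniformly
nondegenerate basis of its range.

Let $\cN$ be the matrix of $\e^{-3}\wA$ in this basis. Since
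$\rho(D)e_j=O(e^{-k_*/\e})$ in $\cY_1$, Lemma \ref{l.jordan} gives
\[
\cN=\begin{pmatrix}0&-\beta/(2c)\\0&0\end{pmatrix}+O(\e^{-3}e^{-k_*/\e}) ,
\qquad\text{hence}\quad \cN^2=O(\e^{-3}e^{-k_*/\e}) .
\]
Thus $(\Lambda-\cN)^{-1}=(\Lambda+\cN)(\Lambda^2-\cN^2)^{-1}=O(|\Lambda|^{-2})$ for
$e^{-k_*/(4\e)}\le|\Lambda|\le\theta$. On the range of $1-\Pi$ the resolvent is
holomorphic in the disc, so it is $O(1)$ by the maximum principle. Altogether
$\|(\lambda-\wA)^{-1}\|\lesssim\e^{-3}(1+|\Lambda|^{-2})$, which implies the
claim.
\end{proof}

The next lemma removes the weight.

\begin{lemma}\label{l.damp}
Let $\gamma:=\re\lambda\in[e^{-k_*/(4\e)},1]$, and let $z\in L^2$ have compactly
supported Fourier transform. Then
$\|z\|\lesssim\gamma^{-4}\|(\lambda-\wA)z\|$.
\end{lemma}

\begin{proof}
By \eqref{sy2} the symbol of $R$ is holomorphic and $O(\gamma^{-1}\la k\ra^{-2})$
for $0\le\im K\le a$. In particular $R:L^2\to H^2$ and $RJ:L^2\to L^2$ are
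$O(\gamma^{-1})$. With $f:=(\lambda-\wA)z$ we have
\[
z=Rf+\tilde z ,\qquad \tilde z:=RJ\cK z .
\]
By \eqref{Kmap}, $J\cK z\in L^2\cap L^2_a$. So $\tilde z$ belongs to the domain of
$\wA$ in $L^2_a$, and it solves $(\lambda-\wA)\tilde z=J\cK Rf$. Lemma
\ref{l.weight} and \eqref{Kmap} give
\[
\|\tilde z\|_{L^2_a}\lesssim(\e^{-3}+\gamma^{-2})\,\e^2\gamma^{-1}\|f\| ,\qquad
\|\cK z\|\lesssim\e^2\|Rf\|+\e^2\|\tilde z\|_{L^2_a}\lesssim\gamma^{-3}\|f\| .
\]
Finally $\|z\|\lesssim\gamma^{-1}(\|f\|+\|\cK z\|)$.
\end{proof}

We return to the true operator $A$.

\begin{proposition}\label{p.res}
There is $\kappa_0>0$ such that, if $\gamma:=\re\lambda\ge e^{-\kappa_0/\e}$,
\begin{equation}\label{resolv}
\|z\|\lesssim(1+\gamma^{-4})\|(\lambda-A)z\| ,\qquad z\in D(A) ,
\end{equation}
with a constant independent of $\lambda$.
\end{proposition}

\begin{proof}
Put $f:=(\lambda-A)z$.

\emph{Step 1: large $\lambda$.} Since $J$ is skew-adjoint,
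$\gamma\la\cL z,z\ra=\re\la f,\cL z\ra$. Since $PJ\cL$ is bounded,
$|\lambda|\,\|Pz\|\lesssim\|f\|+\|z\|$. By \eqref{flat} and \eqref{Kmap},
\[
\|z\|^2\lesssim|\la\cL z,z\ra|+\|Pz\|^2
\lesssim\gamma^{-1}\|f\|\|z\|+|\lambda|^{-2}(\|f\|+\|z\|)^2 .
\]
This gives \eqref{resolv} when $|\lambda|$ exceeds a fixed constant.

By compactness it remains to prove \eqref{resolv} for $\lambda$ in a
neighbourhood, independent of $\e$, of an arbitrary $\lambda_*$ with
$\re\lambda_*\ge0$. The constants, $\kappa_0$ and the smallness of $\e$ may
depend on $\lambda_*$.

\emph{Step 2: nonresonant wave numbers.} Let $\Omega^0_\pm(k):=k\mp\Omega(k)$.
These functions are real analytic, and their moduli tend to infinity. So the
resonant set
\[
\cZ:=\{k\in\R:\ i\Omega_+^0(k)=\lambda_*\ \text{ or }\ i\Omega^0_-(k)=\lambda_*\}=\{k_j\}
\]
is finite, possibly empty. It contains $0$ only if $\lambda_*=0$. At a point
$k_j\ne0$ exactly one branch is resonant, since
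$\Omega^0_--\Omega^0_+=2\Omega\ne0$ there.

Put $I_j:=[k_j-3d,k_j+3d]$. We fix $0<d\le k_*/6$ so small that the $k_j$ are at
least $7d$ apart and that, when $k_j\ne0$, the interval $I_j$ does not contain
$0$. The other branch then has no resonance in such an $I_j$. Let
\[
S:=\{k:\dist(k,\cZ)\ge d\} ,\qquad S':=\{k:\dist(k,\cZ)\ge2d\} ,\qquad
\er:=\|f\|+e^{-d/\e}\|z\| .
\]
For $\lambda$ close to $\lambda_*$ and $\e$ small we have
$|\lambda-i\Omega_\pm|\gtrsim1+|\Omega|$ on $S$. So the multipliers
$R_S:=\one_S(\lambda-J\cL_0)^{-1}$ and $R_SJ$ are $O(1)$. From
$\one_Sz=R_Sf+R_SJ\cK z$ we get, by a Neumann series,
\[
\one_Sz=(1-R_SJ\cK\one_S)^{-1}R_Sf+(1-R_SJ\cK\one_S)^{-1}R_SJ\cK\,(1-\one_S)z .
\]
Let $\varphi:=\min(\dist(k,\R\setminus S),d)$. It vanishes outside $S$ and equals
$d$ on $S'$. By Lemma \ref{l.loc} the Neumann series still converges after
conjugation with $e^{\varphi(D)/\e}$. Hence the last term, multiplied by
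$e^{\varphi(D)/\e}$, has norm $O(\|z\|)$. We obtain
\begin{equation}\label{out}
\|\one_{S'}z\|\lesssim\er .
\end{equation}

\emph{Step 3: decoupling.} Let $\chi:=\one_{I_j}$ and $z^j:=\chi z$. Then
\[
(\lambda-A)z^j=\chi f+J\chi\cK(1-\chi)z-J(1-\chi)\cK\chi z .
\]
In the last two terms split $z=\one_{S'}z+(1-\one_{S'})z$. The first piece is
controlled by \eqref{out}. For the second piece, the projectors on the two
sides of $\cK$ refer to sets at distance at least $d$, so Lemma \ref{l.loc}
applies. The factor $J$ does no harm: $J\chi$ is bounded, and in the last term
we use the estimates of $\cK$ on $H^2$, since $\chi$ maps $L^2$ to $H^2$. Thus
\begin{equation}\label{dec}
\|(\lambda-A)z^j\|\lesssim\er .
\end{equation}

\emph{Step 4: the case $k_j\ne0$.} Suppose that the resonant branch is $+$; the
other case is symmetric. On $I_j$ we have $|\lambda-i\Omega_-|\gtrsim1$. So,
applying $\chi$ to the second component in \eqref{dec},
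\[
\|z^j_-\|\lesssim\er+\e^2\|z^j\| .
\]
On $I_j$ the function $\Omega$ has a fixed sign and does not vanish. Hence
$\chi J^{-1}$ is bounded, and the real number
\[
\mathfrak n:=\la\Omega^{-1}z^j_+,z^j_+\ra-\la\Omega^{-1}z^j_-,z^j_-\ra
\]
satisfies $\|z^j\|^2\lesssim|\mathfrak n|+\|z^j_-\|^2$. Now
\[
\la\chi J^{-1}(\lambda-A)z^j,z^j\ra=i\lambda\,\mathfrak n-\la\cL z^j,z^j\ra ,
\]
and the last term is real. Taking imaginary parts and using \eqref{dec} we get
$\gamma|\mathfrak n|\lesssim\er\|z^j\|$. The three inequalities together give
$\|z^j\|\lesssim(1+\gamma^{-1})\er$.

\emph{Step 5: the case $k_j=0$.} Here $\lambda_*=0$, so we may assume
$\gamma\le1$. On $I_j$ we have $\rho\le e^{-k_*/(2\e)}\le e^{-d/\e}$. So
\eqref{dec} also holds with $\wA$ in place of $A$. If $\kappa_0\le k_*/4$,
Lemma \ref{l.damp} gives $\|z^j\|\lesssim\gamma^{-4}\er$.

Adding \eqref{out} and the estimates of the $z^j$, we arrive at
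\[
\|z\|\lesssim(1+\gamma^{-4})\big(\|f\|+e^{-d/\e}\|z\|\big) .
\]
For $\kappa_0\le d/5$ the last term is absorbed by the left hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lin}]
For a large fixed $C$, the operator $\cL_1:=\cL+CP$ is uniformly bounded and
uniformly positive. The operator $J\cL_1$ is skew-adjoint for the scalar product
$\la\cL_1\cdot,\cdot\ra$, and $A-J\cL_1=-CJP$ is bounded. So $A$ generates a
group, with $\|e^{tA}\|\lesssim e^{C'|t|}$ uniformly in $\e$.

In particular, large real numbers belong to the resolvent set. The norm of the
resolvent blows up at the boundary of that set. So \eqref{resolv} shows that it
contains the whole half plane $\re\lambda\ge e^{-\kappa_0/\e}$.

Let $z\in D(A)$, and let $\vartheta(t)$ be smooth, equal to $0$ for $t\le0$ and
to $1$ for $t\ge1$. Put $g:=\vartheta e^{tA}z$ and $f:=\vartheta'e^{tA}z$, so that
$g_t=Ag+f$. For $\re\lambda$ large their Laplace transforms satisfy
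$\hat g=(\lambda-A)^{-1}\hat f$. Let $e^{-\kappa_0/\e}\le\gamma\le1$. By
\eqref{resolv} the right hand side belongs to the Hardy space of the half plane
$\re\lambda>\gamma$, with norm $O(\gamma^{-4}\|z\|)$. As in the proof of the
Gearhart--Pr\"uss theorem \cite{Pr}, we return to the time variable: the
Paley--Wiener theorem gives
\[
\|e^{-\gamma t}g\|_{L^2(0,\infty;L^2)}\lesssim\gamma^{-4}\|z\| .
\]
For $t\ge2$ the short time bound then yields
$\|e^{tA}z\|\lesssim\|g\|_{L^2(t-1,t;L^2)}\lesssim\gamma^{-4}e^{\gamma t}\|z\|$.
We conclude by choosing $\gamma=1/t$.
\end{proof}

\section{Nonlinear estimates}\label{s.nl}

Recall that $s=3n/2$ with $n\ge2$. In the next two lemmas $U$ is a solution of
\eqref{ham} on $[0,T]$, smooth in time with values in every $\cE^r$. We put
$W:=U-U_\e$ and we assume
\begin{equation}\label{apriori}
\|U_\e\|_s+\sup_{[0,T]}\|W\|_s\le\varpi ,\qquad
\|W(0)\|_s\le2\delta ,\qquad e^{-k_*/\e}\le\delta\le1 ,
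\end{equation}
where $\varpi$ is a small constant depending only on $b$ and $n$. We write
\[
\cM:=\delta+\sup_{[0,T]}\|W\|_s .
\]

\begin{lemma}\label{l.low}
If $T\le e^{\kappa_0/\e}$, then
$\sup_{[0,T]}\|W\|_0\lesssim(1+T)^5(\delta+\cM^2)$.
\end{lemma}

\begin{proof}
The map $\cF$ is smooth from $\cE^{3/2}$ to $\cE^0$. So, by Taylor's formula,
\eqref{res} and Lemma \ref{l.A}, the function $z=\cT W$ solves $z_t=Az+f$ with
$\|f\|\lesssim\delta+\|W\|_{3/2}^2$. The claim follows from the Duhamel formula
and Theorem \ref{t.lin}.
\end{proof}

\begin{lemma}\label{l.high}
If $\varpi$ is small enough, then
$\cM^2\lesssim\delta^2+\sup_{[0,T]}\|W\|_0^2+(1+T)\cM^3$.
\end{lemma}

\begin{proof}
\emph{Step 1: time derivatives.} Let $V_j:=\p_t^jU$. Then $V_j=\cF_j(U)$, where
$\cF_1:=\cF$ and $\cF_{j+1}(U):=\cF_j'(U)\cF(U)$. By induction $\cF_j$ is smooth
from $\cE^{r+3j/2}$ to $\cE^r$ for all $r\ge0$. Its differential at $0$ is
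$A_0^j$, with $A_0:=\cF'(0)$. By \eqref{res}, $\cF_j(U_\e)=O(\delta)$ in every
$\cE^r$. The mean value theorem therefore gives
\begin{equation}\label{Vj}
\|V_j\|_{s-3j/2}\lesssim\delta+\|W\|_s\quad(1\le j\le n) ,\qquad
\|V_n-A_0^nW\|_0\lesssim\delta+\varpi\|W\|_s .
\end{equation}
By \eqref{flat} we have $\|W\|_s\lesssim\|A_0^nW\|_0+\|W\|_0$ and
$\|PA_0^nW\|_0\lesssim\|W\|_0$. We combine these bounds with \eqref{Vj} and with
\eqref{coer} applied to $V_n$. For $\varpi$ small we obtain
\begin{equation}\label{ell}
\|W\|_s^2\lesssim|\la L(U)V_n,V_n\ra|+\|W\|_0^2+\delta^2 .
\end{equation}

\emph{Step 2: the energy.} Write $\p_t^n\nabla H(U)=L(U)V_n+\cR$. Since
$V_{n+1}=\cJ(L(U)V_n+\cR)$, Remark \ref{r.skew} gives
$\la L(U)V_n+\cR,V_{n+1}\ra=0$. Hence the quantity
\[
E:=\tfrac12\la L(U)V_n,V_n\ra+\la\cR,V_n\ra
\]
satisfies
\[
\frac{dE}{dt}=\tfrac12\,d^3H(U)[V_1,V_n,V_n]+\la\p_t\cR,V_n\ra .
\]
By the chain rule, both $\la\cR,V_n\ra$ and $dE/dt$ are linear combinations of
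terms
\[
d^lH(U)[V_{j_1},\dots,V_{j_l}] ,\qquad l\ge3 ,\quad 1\le j_i\le n ,\quad
j_1+\dots+j_l\le2n+1 .
\]
Since $n\ge2$, at most two of the indices are equal to $n$. By \eqref{Vj}, $V_n$
is $O(\delta+\|W\|_s)$ in $\cE^0$, and the other $V_j$ are $O(\delta+\|W\|_s)$ in
$\cE^{3/2}$. By Lemma \ref{l.hess} the symmetric form $d^lH(U)$ is bounded when
two of its arguments lie in $\cE^0$ and the others lie in $\cE^{3/2}$. So every
such term is $O((\delta+\|W\|_s)^3)$.

It follows that $|E(0)|\lesssim\delta^2$ and
$|\la L(U)V_n,V_n\ra|\lesssim\delta^2+(1+T)\cM^3$ on $[0,T]$. Inserting this in
\eqref{ell} we get the claim.
\end{proof}

To treat data which are not smooth we need one more estimate.

\begin{lemma}\label{l.diff}
Let $U^1,U^2$ be solutions of \eqref{ham} on $[0,T]$ with
$\|U^i(t)\|_3\le\varpi$. If $\varpi$ is small, then
$\|U^1(t)-U^2(t)\|_0\lesssim e^{Ct}\|U^1(0)-U^2(0)\|_0$.
\end{lemma}

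\begin{proof}
The difference $V=U^1-U^2$ solves $V_t=\cJ\bar LV$, with
$\bar L:=\int_0^1L(U^2+\tau V)\,d\tau$. The functions $U^i_t=\cF(U^i)$ are bounded
in $\cE^{3/2}$. So, by Lemma \ref{l.hess}, $\bar L$ is Lipschitz in time. By
Remark \ref{r.skew} we have $\la\bar LV,V_t\ra=0$, and clearly
$\|PV_t\|_0\lesssim\|V\|_0$. Hence the derivative of
$\la\bar LV,V\ra+C_0\|PV\|_0^2$ is $O(\|V\|_0^2)$ almost everywhere. We conclude by
\eqref{coer} and Gronwall's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Item (i) is contained in Corollary \ref{c.res}. For item (ii) take
$\kappa:=\min(k_*,\kappa_0)$, so that $\delta^{-1/11}\le e^{\kappa_0/\e}$. The
equations are invariant under $U(t,x)\mapsto U(-t,-x)$, and $U_\e$ is even. So it
is enough to consider $t\ge0$.

Assume first that $U_0=(\eta_0,\p_x\psi_0)$, with $\eta_0,\psi_0\in H^\infty$ and
$\|U_0-U_\e\|_s\le2\delta$. By (G1) the solution given by (LE) is smooth in time.
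Let $T\le\delta^{-1/11}$ be such that it exists on $[0,T]$ and satisfies
$\cM\le\delta^{1/2}$ there. For $\e_0$ and $\delta_0$ small \eqref{apriori} holds.
Lemmas \ref{l.low} and \ref{l.high} then give
\[
\cM\lesssim(1+T)^5(\delta+\cM^2)+(1+T)^{1/2}\cM^{3/2}
\lesssim\delta^{6/11}+\delta^{3/4-1/22}\lesssim\delta^{6/11} .
\]
Thus $\cM\le\frac12\delta^{1/2}$, provided $\delta_0$ is small. By continuity and
by the continuation criterion in (LE), the solution exists up to time
$\delta^{-1/11}$ and satisfies $\|W(t)\|_s\le\delta^{1/2}$.

The pairs $(\eta_0,\p_x\psi_0)$ with $\eta_0,\psi_0\in H^\infty$ are dense in
$\cE^s$. So a datum satisfying \eqref{data} is a limit of data of the kind just
treated. By Lemma \ref{l.diff} the corresponding solutions converge in
$C([0,\delta^{-1/11}];\cE^0)$. Being bounded in $\cE^s$, they also converge
uniformly in $\cE^{3/2}$. The limit is therefore a solution. By weak lower
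semicontinuity it satisfies $\|W(t)\|_s\le\delta^{1/2}$, which is
\eqref{mainest} in the moving frame. Uniqueness follows from Lemma
\ref{l.diff}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply \eqref{mainest} with $\delta=e^{-\kappa/\e}$, then use item (i) and the
embedding $H^1\subset L^\infty$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l.hess}}\label{a.hess}

By (G1), $B$ and $v$ are smooth functions of $U\in\cE^{3/2}$ with values in
$H^1$. Together with (G2) and the fact that $H^1$ is an algebra, this shows that
the right hand side of \eqref{hess} is a bounded quadratic form on $\cE^0$,
which depends smoothly on $U\in\cE^{3/2}$. By density it is thus enough to prove
\eqref{hess} when $\eta,\psi$ and their variations $\zeta,\dot\psi$ belong to
$H^\infty$. Then $\phi=\dot\psi-B\zeta$.

The contribution of the surface tension is immediate, and we leave it out. The
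rest of the gradient is
\[
\nabla_\psi H=G\psi+c\eta_x ,\qquad
\nabla_\eta H=\eta-c\psi_x+\tfrac12\psi_x^2-\tfrac12(1+\eta_x^2)B^2 .
\]
By (G3) the variation of $G\psi$ is $G\phi-(v\zeta)_x$. Using the definition of
$B$, the variation of $\frac12\psi_x^2-\frac12(1+\eta_x^2)B^2$ is
\[
v\dot\psi_x-Bv\zeta_x-B\big(G\phi-(v\zeta)_x\big)=v\dot\psi_x-B\,G\phi+Bv_x\zeta .
\]
Pairing with $(\zeta,\dot\psi)$, we find that the Hessian is
\[
\la\phi,G\phi\ra+\int\big(2(v-c)\zeta\dot\psi_x+(1+Bv_x)\zeta^2\big)dx .
\]
We now insert $\dot\psi_x=\phi_x+(B\zeta)_x$ and use
\[
\int2(v-c)\zeta(B\zeta)_x\,dx=\int\big((v-c)B_x-Bv_x\big)\zeta^2\,dx .
\]
This gives \eqref{hess}. \qed

\section{Proof of Lemma \ref{l.symb}}\label{a.symb}

Write $k=r+it$, with $|t|\le a\e$. The functions $m$, $\nu$ and $\Omega_\pm$ are
holomorphic and $O(\la k\ra^2)$ in a fixed strip around the real axis. Moreover
\[
\re\rho=e^{-k_*/\e}\cosh(r/\e)\cos(t/\e)>0 .
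\]
If $|r|\ge2k_*$, then $\re\rho\ge\frac14e^{|r|/(2\e)}$. For $\e$ small this exceeds
any given multiple of $\la k\ra^3$, and all the claims follow.

Let $|r|\le2k_*$, with $k_*$ small. We have
\[
m(k)=\beta\e^2\mu\,k\coth k+(k\coth k-1-bk^2)
=\beta\e^2\big(\mu+K^2+O(k_*^2\la K\ra^2)\big) .
\]
Since $\re(\mu+K^2)\ge\mu-a^2+(\re K)^2$, we get $\re m\gtrsim\e^2\la K\ra^2$. This
proves \eqref{sy1}.

By \eqref{nu}, $\Omega(k)=k-\frac\beta2k^3+O(k^5)$. So, for $k_*$ and $\e$ small,
\[
\Omega_+'(r)\ge\beta\Big(\frac{\e^2}3+r^2\Big) ,\qquad \Omega_-'(r)\ge1 ,\qquad
|\Omega_\pm'''(k)|\le6\beta .
\]
The functions $\Omega_\pm$ are real on the real axis, so Taylor's formula gives
$|\im\Omega_\pm(k)-t\Omega_\pm'(r)|\le\beta|t|^3$. For $0\le t\le\e/4$ we deduce
\[
\im\Omega_+\ge\beta t\Big(\frac{\e^2}4+r^2\Big) ,\qquad \im\Omega_-\ge\frac t2 .
\]
Since $\re\ell_\pm=\re\rho+\im\Omega_\pm$ and $\la k\ra\lesssim1$ in this region,
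\eqref{sy2} and \eqref{sy3} follow. \qed

\end{document}
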